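\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\num}{\mathsf n}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ind}{Ind}
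\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{The Guillemin-Sternberg formula for non proper moment maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider connected linear real reductive groups $H\subset G$, and tempered
representations $\Pi$ of $G$ and $\sigma$ of $H$ attached to closed regular
coadjoint orbits $M$ and $O$. If one of them is a discrete series, we show that
the multiplicity of $\sigma$ in $\Pi|_H$ is the quantization of the reduced space
$M_O$, as soon as $M_O$ is compact. The moment map need not be proper, and
$\sigma$ may lie in the continuous spectrum. If both are discrete series,
compactness is not needed either: the multiplicity, finite or infinite, is the
dimension of the space of sections of a line bundle on $M_O$.

\vskip 0.5\baselineskip
\noindent{\bf R\'esum\'e}
\vskip 0.5\baselineskip\noindent
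Consid\'erons des groupes r\'eductifs r\'eels lin\'eaires connexes $H\subset G$, et
des repr\'esentations temp\'er\'ees $\Pi$ de $G$ et $\sigma$ de $H$, attach\'ees \`a
des orbites coadjointes r\'eguli\`eres ferm\'ees $M$ et $O$. Si l'une d'elles est une
s\'erie discr\`ete et si l'espace r\'eduit $M_O$ est compact, la multiplicit\'e de
$\sigma$ dans $\Pi|_H$ est la quantification de $M_O$, que l'application moment
soit propre ou non. Pour deux s\'eries discr\`etes, elle est toujours la dimension
de l'espace des sections d'un fibr\'e en droites sur $M_O$.
\end{abstract}

\maketitle

\section{Introduction}

The principle of Guillemin and Sternberg \cite{GS} predicts branching laws. Suppose
that a representation $\Pi$ of $G$ is attached to a coadjoint orbit $M$, and a
representation $\sigma$ of a subgroup $H$ to an orbit $O$. Let $p:M\to\fh^*$ be the
restriction map. Then the multiplicity $m(\Pi,\sigma)$ of $\sigma$ in $\Pi|_H$ should
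be the quantization $Q(M_O)$ of the reduced space $M_O=p^{-1}(O)/H$. For compact
groups, see \cite{Me}, and \cite{P2} for the quantization with $\rho$-correction,
which is the one used here.

For a real reductive group $G$, Paradan \cite{P1} proved this for discrete series
restricted to a maximal compact subgroup. Duflo and Vergne \cite{DV} treated all
closed regular orbits $M$ and all compact connected subgroups $H$ such that $p$ is
proper. Hochs, Song and Yu \cite{HSY} allowed singular parameters, and Paradan
\cite{P3} allowed a non compact subgroup when $\Pi$ is a discrete series. These
theorems all require a proper moment map, and they only concern discrete sums with
finite multiplicities. This already excludes the tensor product of a holomorphic
and an antiholomorphic discrete series of $SL(2,\R)$. Beyond the proper case, much
is known for the Gan-Gross-Prasad pairs; see for instance \cite{He,NV,Ko,AC}.

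We remove the hypothesis of properness, for an arbitrary reductive subgroup $H$. As
in \cite{DV}, we assume that $\fh$ contains no non zero ideal of $\fg$. Theorem
\ref{main} says that
$$m(\Pi,\sigma)=Q(M_O)$$
if $\Pi$ or $\sigma$ is a discrete series and the single space $M_O$ is compact.
This applies to the discrete spectrum of $\Pi|_H$ for any closed regular orbit
$M$, and to the whole spectrum when $\Pi$ is a discrete series. If both
representations are discrete series, we need no hypothesis on $M_O$. It is a
quasi-projective orbifold with a line bundle $\cL$, and
$$m(\Pi,\sigma)=\dim H^0(M_O,\cL)\in\mathbb N\cup\{\infty\}.$$

The multiplicity is the rank of a Hermitian form on the space of
$\fh$-coinvariants of a Harish-Chandra module. We compute this space by geometric
invariant theory. If the form had a kernel, tensoring with finite dimensional
representations would produce a large kernel for large parameters. Kirillov's
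character formula shows that there is no room for it.

Our proof uses the discrete series to move the parameter into general position. So
it does not cover the case where neither $\Pi$ nor $\sigma$ is a discrete series.
When only one of them is and $M_O$ is not compact, it only gives an upper bound.

\section{Reduced spaces and Kronheimer's metrics}\label{geom}

Let $\mathbf H\subset\mathbf G$ be connected reductive algebraic groups over $\R$,
and $H\subset G$ the identity components of their groups of real points. Bold
letters denote complexifications. Fix a Cartan involution $\theta$ preserving $H$.
We identify Lie algebras with their duals by an invariant form, positive on the
compact part and negative on the non compact part. Moment maps are normalized so
that their value at a fixed point is the weight of the prequantum line bundle.

A \emph{parameter} for $G$ consists of a $\theta$-stable Cartan subgroup $TA$, with
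$T$ compact and $A$ a vector group, a regular element
$\lambda+\zeta\in\ft^*\oplus\fa^*$, and a character $\chi$ of $T$ of weight
$\lambda+\rho_n-\rho_c$. Here $\rho_n,\rho_c$ are the half sums of the non compact
and compact imaginary roots positive on $\lambda$. The representation
$\Pi(\lambda+\zeta,\chi)$ attached to the orbit of $\lambda+\zeta$ is parabolically
induced from $\delta\otimes e^{i\zeta}$, where $\delta$ is the discrete series with
Harish-Chandra parameter $\lambda$ and Blattner parameter $\chi$
\cite[\S6.6]{Vo}. These are the representations $Q(M,\tau)$ of \cite{DV}. They form
a set of full Plancherel measure, and the discrete series are those with $\fa=0$.

Let $\Pi$ and $\sigma$ be such representations of $G$ and $H$, with orbits $M$ and
$O$. \emph{We assume that one of them is a discrete series.} We call $D$ the
corresponding group ($D=H$ if both are), and $T_D$ its compact Cartan subgroup.
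Embed $H$ diagonally in $G'=G\times H$. Let $K=(G')^\theta$ and
$\fg'_\C=\fk\oplus\fp$. For a $\theta$-stable subgroup $S$ we write similarly
$K_S,\fk_S,\fp_S$. From now on $(TA,\lambda+\zeta,\chi)$ is the parameter of the
representation $\Pi\otimes\bar\sigma$ of $G'$, whose orbit is $M\times(-O)$.

If a real cocharacter $\beta$ acts on a vector space $V$, let $|V|_\beta$ be the sum
of the absolute values of its weights. \emph{We assume that $\fh$ contains no non
zero ideal of $\fg$.} Then $\fh$ acts faithfully on $\fg/\fh$, so that
\begin{equation}\label{gap}
|\fg'|_\beta-2|\fh|_\beta=|\fg/\fh|_\beta\geq c|\beta|
\end{equation}
for some $c>0$ and all real cocharacters $\beta$ of $\mathbf H$.

The kernels of the weights in $\fg'_\C$ of a maximal torus of $\mathbf H$ cut its
space of real cocharacters into a fan of pointed cones. Let $\mathcal B$ be the
finite set of cocharacters of the complexification of $TA$ which are conjugate in
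$\mathbf G'$ to the primitive generator of a ray of this fan. We say that
$\lambda'\in\ft^*$ is \emph{generic} if $\langle\lambda',\beta\rangle\neq0$ for all
$\beta\in\mathcal B$. No element of $\mathcal B$ vanishes on $\ft_D^*$, so
$\lambda$ becomes generic after a small move in the direction of $\ft_D^*$. A
\emph{chamber} is a connected component of the set of generic elements which are
orthogonal to no root, except the real roots.

Choose a chamber $\cC$ with $\lambda\in\bar\cC$, and a generic $\lambda'\in\bar\cC$
such that $\lambda'+\zeta$ is regular. Define
$$M'=G'(\lambda'+\zeta),\qquad M_O=(M'\cap\fh^\perp)/H,\qquad
2d=\dim M'-2\dim H.$$
If $\lambda$ is generic we may take $\lambda'=\lambda$, and then $M_O=p^{-1}(O)/H$.
Otherwise $M_O$ is the usual desingularization by a shift, as in \cite{DV,P3}. We
will see that $M_O$ is a symplectic orbifold of dimension $2d$, possibly empty or
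disconnected. The line bundle $\cL=G'\times_{TA}\C_\chi$, with $A$ acting trivially
on $\C_\chi$, descends to $M_O$. If $M_O$ is compact, its quantization is the
Riemann-Roch number \cite{Ka}
$$Q(M_O)=RR(M_O,\cL).$$
The $\rho$-correction is contained in $\chi$.

We now give an algebraic model of $M_O$. Let $L$ be the centralizer of $\ft$ in
$G'$. It is connected, and split modulo its center. Let $\fl$ be its complexified
Lie algebra and $W_L$ its Weyl group. Let $\fu$ (resp. $\bar\fu$) be the sum of the
root spaces positive (resp. negative) on $\cC$, and $\bar\fq=\fl\oplus\bar\fu$. Let
$\Lambda\subset\ft^*$ be the lattice of weights of $\mathbf G'$ vanishing on $\fa$.
Each $\eta\in\Lambda$ is a character of $\mathbf L$, and defines a line bundle
$\cO(\eta)$ on $\mathbf G'/\bar{\mathbf Q}$, ample if $\eta\in\cC$. Put
$$\hat N=\mathbf G'/\bar{\mathbf Q}\times\fg'_\C\ \supset\
N=\mathbf K\times_{\mathbf K\cap\bar{\mathbf Q}}(\bar\fq\cap\fp)\ \supset\
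Y=\{(z,\xi)\in N:\ \xi\perp\fp_H\}.$$
Let $r=\dim\fa$. Homogeneous generators of $\C[\fp_L]^{K_L}$ define a flat map
$\Phi:\fp_L\to\C^r$, which is smooth along its fiber $\mathbf K_L\zeta$ \cite{KR}.
We also denote by $\Phi$ the resulting map $N\to\C^r$, and by $N_c,Y_c$ the fibers
over $c$. The character $\chi$ defines an algebraic line bundle $\cL$ on
$$N_{\Phi(\zeta)}=\mathbf K\times_{\mathbf T\exp(\bar\fu\cap\fk)}
(\zeta+\bar\fu\cap\fp).$$

A point $y\in\hat N$ is stable (resp. semistable) for $\mathbf H$ if, whenever
$\beta\ne0$ and $\lim_{t\to0}\beta(t)y$ exists, the weight of $\beta$ on
$\cO(\lambda')$ at the limit is $>0$ (resp. $\geq0$). By linearity this makes sense
for real $\lambda'$ and $\beta$. We denote stable loci by a superscript $st$, and we
put $\cY=Y^{st}/\mathbf K_H$, $\cY_c=Y_c^{st}/\mathbf K_H$.

\begin{lemma}\label{stable}
{\rm(i)} Semistable points of $\hat N$ are stable, and $\hat N^{st}$ depends only
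on $\cC$. The semistable locus of $N$ for $\mathbf K_H$ is
$N^{st}=N\cap\hat N^{st}$.

{\rm(ii)} The map $N^{st}\to\fp_H^*\times\C^r$ given by $\xi|_{\fp_H}$ and $\Phi$ is
flat. It is smooth over $\fp_H^*\times\{\Phi(\zeta)\}$.

{\rm(iii)} If one fiber $\cY_c$ is compact, then $\cY\to\C^r$ is proper.
\end{lemma}

\begin{proof}
(i) Fix $y$ and a maximal torus of $\mathbf H$. The set of $\beta$ for which the
limit exists is a union of closed cones of the fan. By the Bruhat decomposition,
the weight is linear on each of them. So it is enough to test rays. On a ray the
weight is some $\langle\lambda',\beta'\rangle$ with $\beta'\in\mathcal B$. It is non
zero, and its sign depends only on $\cC$. For the last assertion, take
$\lambda'\in\Lambda\cap\cC$. A point is semistable when its orbit closure meets the
zero level of the standard moment map of a maximal compact subgroup. On $N$, the
moment map for the compact form of $\mathbf H$ takes values in $\fk_H$, so it has
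the same zeros as the moment map for $K_H$.

(ii) It suffices to show that the map
$\mathbf K\times(\bar\fq\cap\fp)\to\fp_H^*\times\fp_L$,
$(k,\xi)\mapsto(k\xi|_{\fp_H},\xi_\fl)$, is a submersion over stable points. Suppose
that $(Z,Z')$ annihilates the image of its differential. Varying $k$ gives
$[Z,k\xi]=0$. Varying $\xi$ in $\bar\fu\cap\fp$ gives $Z\in k\bar\fq$. So $Z$ fixes
a stable point, hence $Z=0$, and then $Z'=0$.

(iii) The variety $\cY$ is projective over its image $V$ in the affine cone
$\operatorname{Spec}\C[N]^{K_H}$. It is enough to show that the fiber $V_0$ contains
at most the vertex, for then $V\to\C^r$ is finite. By hypothesis $V_c$ is finite,
which settles the case $c=0$. Otherwise let $\Gamma$ be the closure of the orbit of
$c$ under the scaling action of $\C^*$. Over $\Gamma\setminus\{0\}$, the variety $V$
consists of finitely many $\C^*$-orbits. By (ii) the map $V|_\Gamma\to\Gamma$ is
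open, so $V_0$ lies in the closure of these orbits.
\end{proof}

\begin{proposition}\label{rotation}
The space $M_O$ is a symplectic orbifold, and $(M_O,\cL)$ is diffeomorphic to
$(\cY_{\Phi(\zeta)},\cL)$. The symplectic form becomes a K\"ahler form, of class
$2\pi c_1(\cO(\lambda'))$.
\end{proposition}

The proof follows Vergne's approach to the Kostant-Sekiguchi correspondence
\cite{Ve}; see also \cite[\S3]{Bi}. We recall the results of Kronheimer \cite{Kr}
and Biquard \cite{Biq}. Let $G'_u\supset H_u$ be the compact forms. Let $\cM$ be the
space of solutions $B:[0,\infty)\to(\fg'_u)^3$ of Nahm's equations
$\dot B_1=-[B_2,B_3]$ (and cyclic permutations), whose limit is conjugate under
$G'_u$ to the regular triple $(\lambda',-i\zeta,0)$. It has a hyperk\"ahler
structure $(I_j,\omega_j)$. The metric is the quotient of the $L^2$ metric by the
gauge transformations trivial at $t=0$, and the moment maps of $G'_u$ are
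$\mu_j=B_j(0)$. For $I_3$, the map $x=\mu_1+i\mu_2$ identifies $\cM$ with the
complex symplectic orbit $\mathbf G'(\lambda'+\zeta)$. For $I_1$, we have
$\cM=\mathbf G'\times_{\bar{\mathbf Q}}(\mathbf L\zeta+\bar\fu)\subset\hat N$, with
$\xi=i(\mu_2+i\mu_3)$.

\begin{proof}
The manifold $\cM$ retracts equivariantly on the $G'_u$-orbit of the constant
solution. So the equivariant class of $(\omega_1,\mu_1)$ is that of
$\cO(\lambda')$, as one sees at that point.

Nahm's equations give $\ddot B_1=-(\operatorname{ad}B_2)^2B_1-
(\operatorname{ad}B_3)^2B_1$. So each $|B_j|^2$ is convex and bounded, hence non
increasing. The vector field of $Z\in\fg'_u$ is represented by the infinitesimal
gauge transformation $\max(1-(1+|\mu|)t,0)Z$. Its squared norm is therefore at most
$C(1+|\mu|)|Z|^2$, and $(1+|\mu|)^{1/2}$ is a Lipschitz function on $\cM$.

Let $\mathbf H$ act holomorphically for $I_j$, with $j=1$ or $3$. Consider a curve
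$y(t)=\exp(itZ)y$, where $0\neq Z\in\fh_u$. The slope $h(t)$ of the Kempf-Ness
function along this curve is $\pm\langle\mu_j(y(t)),Z\rangle$, and $h'=|\dot y|^2$.
Hence
$$(1+|\mu(y(t))|)^{1/2}\leq C+C\sqrt{t(h(t)-h(0))}.$$
If $y(t)$ has no limit, then $\xi$ (or $x$) grows exponentially, so
$h(t)\to+\infty$. If $j=1$, $y$ is stable and $y(t)$ has a limit, then $h(t)$ tends
to the weight of $\cO(\lambda')$, which is positive. If $j=3$ and $x\perp\fh$,
there is no limit. Otherwise there would be a limit $x_0$ for a ray $\beta$ of the
fan. It would commute with $\beta$ and be orthogonal to it. Conjugating $x_0$ to
$\lambda'+\zeta$ and separating real and imaginary parts, we would get
$\langle\lambda',\beta'\rangle=0$ for some $\beta'\in\mathcal B$.

So the Kempf-Ness function is proper and strictly convex, for $j=1$ if $y$ is
stable and $\xi\perp\fh$, and for $j=3$ if $x\perp\fh$. Such a point is written,
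uniquely and smoothly, as $\exp(iZ)y_0$, where $Z\in\fh_u$ and $y_0$ lies in the
common zero set $\mathcal Z$ of the three moment maps of $H_u$. Conversely, points
of $\mathcal Z$ are semistable since $h$ increases, hence stable.

The involution $B\mapsto(\theta B_1,-\theta B_2,-\theta B_3)$ acts on $x$ by
conjugation with respect to $\fg'$. It acts on $(z,\xi)$ by
$(\theta z,-\theta\xi)$, since $\xi$ is generically injective on $\cM$. The
component of its fixed locus through the constant solution is $M'$ in the first
description, and $N_{\Phi(\zeta)}$ in the second. On this component $\omega_1$ is
both the symplectic form of $M'$ and a K\"ahler form. By uniqueness of $(Z,y_0)$,
$$M'\cap\fh^\perp=H\times_{K_H}(\mathcal Z\cap M'),\qquad
Y^{st}_{\Phi(\zeta)}=\mathbf K_H\times_{K_H}(\mathcal Z\cap M').$$
So both quotients are $(\mathcal Z\cap M')/K_H$. The two bundles $\cL$ are
$K$-equivariantly isomorphic, since $M'$ retracts equivariantly on $K/T$.
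\end{proof}

Suppose that $\fa=0$. Then $\cY=\cY_0=M_O$. The circle acts on $\cM$ by rotating
$\xi$, and its moment map for $\omega_1$ is the energy (see \cite{Bi})
$$e=\tfrac12\int_0^\infty(|B_2|^2+|B_3|^2)\,dt .$$
It is the sum of the energies for the two factors $G$ and $H$. For $x\in M'$, put
$x(t)=B_1+iB_2$ and $Z(t)=-iB_3\in\fp\cap\fg'$. Then
\begin{equation}\label{path}
x(0)=x,\qquad \dot x=[Z,x],\qquad \lim_{t\to\infty}x(t)_\fp=0,\qquad
\int_0^\infty|Z(t)|\,|x(t)_\fp|\,dt\leq e(x).
\end{equation}
The derivative of $|x(t)|$ is $O(|Z|\,|x_\fp|)$. So $|x|\leq|\lambda'|+Ce(x)$, and
$e$ is proper on $M'$. By restriction to $\mathcal Z$, it gives a proper moment map
for the circle action on $\cY$.

\section{Cohomological induction and Teleman's theorem}\label{alg}

We recall Vogan's description of the representations $\Pi(\lambda+\zeta,\chi)$
(\cite[\S\S4.3, 5.3, 6.6]{Vo}, \cite[Ch.~XI]{KV}). There is an irreducible
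representation $E$ of $K_L$, the product of a fine representation by
$\bigwedge^{\rm top}(\fu\cap\fp)$, whose restriction to $T$ is the sum of the
distinct $W_L$-conjugates $\chi'$ of $\chi$. Its weights are of the form
\begin{equation}\label{fine}
\lambda+\rho(\fu\cap\fp)-\rho(\fu\cap\fk)+\gamma,\qquad\text{with}\quad
\langle\gamma,\beta\rangle\leq\tfrac14(|\fp_L|_\beta-|\fk_L|_\beta)
\end{equation}
for all cocharacters $\beta$ of $\mathbf K_L$. Here $\rho(\cdot)$ is half the trace.
The inequality expresses that, for the highest weight $\gamma$ of a fine
representation of a split semisimple group, $\gamma+2\rho_c$ lies in the convex hull
of the Weyl orbit of $\rho$ (see also \cite[\S\S1--2]{SRV}).

Put $E'=E\otimes\bigwedge^{\rm top}(\fu\cap\fk)$. Let $J$ be the quotient of
$\cU(\fl)\otimes_{\cU(\fk_L)}E'$ obtained by imposing the infinitesimal character
$i\zeta$ on the split factor of $\fl$. We give degree $1$ to $\fp$, and degree $0$
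to $\fk$ and $E'$. By \cite{KR}, $\gr J=\C[\fp_L]/(\Phi)\otimes E'$, which is
$\Ind_T^{K_L}E'$ as a $K_L$-module. The principal series of $L$ with continuous
parameter $\zeta$ which contain $E'$ are irreducible and inequivalent, as $\zeta$ is
regular for $L$. So $J$ maps onto their sum, and this map is an isomorphism by
comparison of $K_L$-types.

Let $\bar\fu$ act by zero on $J$, and let $\mathcal H(\fg',K)$ be the Hecke algebra.
Cohomological induction is computed by the Koszul complex
$$\cK_j=\mathcal H(\fg',K)\otimes_{K_L}
\Big(\textstyle\bigwedge^j(\bar\fq/\fk_L)\otimes J\Big).$$
As $\lambda\in\bar\cC$, the results quoted above say that its homology is
concentrated in degree $q=\dim(\fu\cap\fk)$, where it is the Harish-Chandra module
$\cV$ of $\bigoplus_{\chi'}\Pi(\lambda+\zeta,\chi')$. Define
$$W=\cV/\fh\cV.$$
Let $\cE$ be the vector bundle on $N$ with fiber $E$. Cohomology on $\cY_c$ means
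the $K_H$-invariant part of algebraic cohomology on $Y^{st}_c$.

We use Teleman's theorem \cite{Te} in the form given in \cite{HL}. Let a reductive
group $\mathbf S$ act on a smooth variety $N$, projective over an affine variety,
with an ample equivariant line bundle. Each unstable stratum comes with a
cocharacter $\beta$ and a set of $\beta$-fixed points $y$, at which the ample bundle
has negative weight. Suppose that, for all these $(\beta,y)$, the weights of an
equivariant vector bundle $\mathcal F$ are strictly less than
\begin{equation}\label{window}
\tfrac12\Tr(\beta|T_y^*N)+\tfrac12|T_yN|_\beta-\tfrac12|\mathfrak s|_\beta ,
\end{equation}
which is the weight of the determinant of the conormal bundle of the stratum. Then
$H^*(N,\mathcal F)^{\mathbf S}=H^*(N^{ss},\mathcal F)^{\mathbf S}$. Related weight
conditions for $D$-modules appear in \cite{MN}.

\begin{proposition}\label{coinv}
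The space $W$ has a filtration $F_jW$, $j\geq0$, with a graded injection
$\gr W\subset H^0(\cY_0,\cE)$.

{\rm(a)} If $M_O$ is compact, then $\dim W=\dim E\cdot Q(M_O)$.

{\rm(b)} If $\fa=0$, then $\gr W=H^0(M_O,\cL)$, and $H^i(M_O,\cL)=0$ for $i>0$.
\end{proposition}

\begin{proof}
Each $\cK_j$ is obtained from a $K$-module by applying
$\cU(\fg')\otimes_{\cU(\fk)}$. So it is projective, and the complex splits in
degrees below $q$. Hence $\cK/\fh\cK$ has homology $0$ in degrees $<q$, and $W$ in
degree $q$.

Filter $\cK$ by the total degree in $\fp$. This filters $\cV$ and $W$. The terms of
$\gr\cK$ are free over $S(\fp)$. Write
$\bar\fq/\fk_L=(\bar\fq\cap\fp)\oplus(\bar\fu\cap\fk)$. In $\gr\cK$, the first
summand gives the Koszul resolution of $S(\fp)\otimes_{S(\bar\fq\cap\fp)}\gr J$,
which is the space of $E'$-valued functions on the fiber of
$N_0\to\mathbf K/\mathbf K\cap\bar{\mathbf Q}$. The second gives, after Poincar\'e
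duality, Bott's complex for cohomology on this flag variety. Thus $\gr\cK$
represents $R\Gamma(N_0,\cE)$, the homological degree $q-i$ corresponding to $H^i$.
By the Poincar\'e-Birkhoff-Witt theorem,
$\gr(\cK/\fh\cK)=(\gr\cK/\fp_H\gr\cK)^{K_H}$. Therefore
\begin{equation}\label{hyper}
H_{q-i}(\gr(\cK/\fh\cK))=\mathbb H^i\big(N,\cE\otimes
\textstyle\bigwedge(\fp_H\oplus\C^r)\big)^{K_H},
\end{equation}
where the right hand side involves the Koszul complex of the equations of $Y_0$.

We check Teleman's condition for the terms of this complex, with
$\mathbf S=\mathbf K_H$ and a rational polarization $\lambda''\in\cC$ close to
$\lambda$. Conjugate $y$ to the base fiber and $\beta$ into $\mathbf K_L$. The
weights of $T^*_yN$ are those of $(\bar\fu\cap\fk)\oplus(\fu\cap\fp)\oplus\fp_L$. So
their half sum is $\rho(\fu\cap\fp)-\rho(\fu\cap\fk)$, and
$$|T_yN|_\beta=\tfrac12|\fg'|_\beta+\tfrac12(|\fp_L|_\beta-|\fk_L|_\beta).$$
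The weights of $\bigwedge\fp_H$ are at most $\frac12|\fp_H|_\beta$. By
\eqref{fine}, the difference between a weight of $\cE\otimes\bigwedge\fp_H$ and the
number \eqref{window} is at most
$$\langle\lambda,\beta\rangle-\tfrac14|\fg'|_\beta+\tfrac12|\fh|_\beta .$$
This is negative by \eqref{gap}, since $\langle\lambda'',\beta\rangle<0$ and
$\lambda''$ is close to $\lambda$.

So we may replace $N$ by $N^{st}$ in \eqref{hyper}. There the Koszul complex is a
resolution, by Lemma \ref{stable}. Hence \eqref{hyper} equals $H^i(\cY_0,\cE)$. It
vanishes for $i<0$, so no differential of the spectral sequence arrives in degree
$q$. This gives the injection.

(a) By Lemma \ref{stable} and Proposition \ref{rotation}, $\cY\to\C^r$ is flat and
proper. Taking Euler characteristics in the spectral sequence, we get
$$\dim W=RR(\cY_0,\cE)=RR(\cY_{\Phi(\zeta)},\cE).$$
On $\cY_{\Phi(\zeta)}$, the bundle $\cE$ is the sum of the line bundles defined by
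the characters $\chi'$. Replacing $\chi$ by $w\chi$ amounts to replacing $\zeta$ by
$w^{-1}\zeta$. As the set of $L$-regular elements of $\fa_\C$ is connected, these
line bundles all have the same Riemann-Roch number $Q(M_O)$.

(b) Here $N$ is the conormal bundle of a closed $\mathbf K$-orbit in the flag
variety. The bundle $\cE=\cL$ is the graded of the twisted $D$-module of
$\Pi\otimes\bar\sigma$ for the filtration by normal order, which is its Hodge
filtration. For a dominant twist, the terms of the Hodge filtration have no higher
cohomology (\cite{DaV}, see also \cite{SV}). So $H^i(N,\cL)=0$ for $i>0$. Then
$\gr\cK$ splits over $S(\fp)$ in degrees below $q$, and \eqref{hyper} vanishes for
$i>0$. The spectral sequence degenerates.
\end{proof}

When $\fa=0$, we have also obtained $\gr\cV=H^0(N,\cL)$. So the highest weights of
$K$ in $\gr_j\cV$ are sums of $\chi$ and of $j$ positive non compact roots. The same
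holds for $\Pi$ and for $\bar\sigma$ separately, and the filtration of $\cV$ is the
tensor product of their filtrations.

The coefficients of $\cV$ are bounded by multiples of Harish-Chandra's function
$\Xi$. For $Z\in\fp\cap\fh$, we have
$\Xi(\exp Z)\leq C(1+|Z|)^Ce^{-|\fg'|_Z/4}$, while the Jacobian of polar coordinates
on $H$ is $O(e^{|\fh|_Z/2})$. By \eqref{gap}, the integral
$$\langle u,u'\rangle_H=\int_H\langle hu,u'\rangle\,dh$$
converges absolutely. It defines a Hermitian form on $W$. Let $W^0$ be its kernel.

For $\eta\in\Lambda\cap\cC$, we denote by $\cV_\eta,W_\eta,W^0_\eta$ the spaces
attached to the parameter $(\lambda+\eta+\zeta,\chi\otimes\C_\eta)$. They come from
$J\otimes\C_\eta$, and Proposition \ref{coinv} applies to them with the same
varieties and the bundle $\cE\otimes\cO(\eta)$.

\begin{lemma}\label{translation}
Suppose that $W^0\neq0$. There are constants $c,C>0$ and a basis $(\eta^i)$ of
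$\ft^*$, contained in $\Lambda\cap\cC$, such that
$$\dim(W^0_\eta\cap F_{C|\eta|}W_\eta)\geq c|\eta|^d\qquad
\text{for all non zero }\eta\in\textstyle\sum\mathbb N\eta^i.$$
\end{lemma}

\begin{proof}
Let $V_\eta$ be the representation of $\mathbf G'$ with highest weight $\eta$, and
$$A_\eta=(S(\fg'_\C)\otimes V_\eta)^H=H^0(\hat N,\cO(\eta))^H.$$
The Mackey isomorphism $\cK(J)\otimes V_\eta\simeq\cK(J\otimes V_\eta)$ and the
projection $V_\eta\to V_\eta/\bar\fu V_\eta=\C_\eta$ give a map of complexes of
$(\fg',K)$-modules $t:\cK(J)\otimes V_\eta\to\cK(J\otimes\C_\eta)$. It is filtered,
with $V_\eta$ in degree $0$, and its graded is the multiplication by sections of
$\cO(\eta)$.

Let $a\in A_\eta$ be homogeneous of degree $j$. Symmetrize it to an $H$-invariant
element $\sum a_i\otimes v_i$ of $\cU(\fg')\otimes V_\eta$. The map
$u\mapsto t(\sum a_iu\otimes v_i)$ commutes with $\fh$. It induces a map
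$W\to W_\eta$ of degree $j$, whose graded is the multiplication by $a$. This map
sends $W^0$ into $W^0_\eta$. Indeed, let $u'$ be a $K$-finite linear form on
$\cV_\eta$, and write $u'\circ t=\sum u'_l\otimes v'_l$. By invariance of $a$, for
$h\in H$,
$$\Big\langle h\,t\big(\textstyle\sum a_iu\otimes v_i\big),u'\Big\rangle
=\sum_{i,l}\langle v_i,v'_l\rangle\,\langle hu,{}^ta_i\,u'_l\rangle ,$$
and the integral of the right hand side vanishes if $u$ represents an element of
$W^0$.

Let $s\in H^0(\cY_0,\cE)$ be the symbol of a non zero element of $W^0$. By Lemma
\ref{stable}, $Y_0^{st}$ is a local complete intersection of dimension
$d+\dim K_H$, so it has no embedded component. Hence the support of $s$ contains an
irreducible component $Y'$. Elements of $A_\eta$ which are linearly independent on
$Y'$ remain so after multiplication by $s$.

The involution $(z,\xi)\mapsto(\theta z,-\theta\xi)$ fixes $N$, so
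$\fh_\C y\cap T_yN=\fk_Hy$ for $y\in N$. An orbit of $\mathbf H$ therefore meets $N$
in finitely many orbits of $\mathbf K_H$. So the image of $Y'$ in
$\hat N^{st}/\mathbf H=\operatorname{Proj}\bigoplus_kA_{k\eta}$ has dimension $d$.
Take any basis in $\Lambda\cap\cC$. Replacing its vectors by multiples, we may
assume that each $A_{\eta^i}$ contains $d+1$ homogeneous elements which are
algebraically independent on $Y'$. For $\eta=\sum k_i\eta^i$, their products give at
least $\binom{\max k_i+d}{d}$ elements of $A_\eta$, of degree $O(|\eta|)$, linearly
independent on $Y'$.
\end{proof}

\section{Kirillov's formula and localized vectors}

Define $m(\Pi,\sigma)\in\mathbb N\cup\{\infty\}$ as the rank of
$\langle\ ,\ \rangle_H$ on the $K$-finite vectors of $\Pi\otimes\bar\sigma$. By
\eqref{gap}, the $K$-finite coefficients of $\Pi$ restrict to Schwartz functions on
$H$. The Plancherel formula of $H$ gives
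$\langle u,u'\rangle=\int\sum_j\langle u\otimes\bar w_j,u'\otimes\bar
w_j\rangle_H\,d\sigma$, where $(w_j)$ is an orthonormal basis of $\sigma$. As in
\cite[\S6.2]{SaV}, it follows that
\begin{equation}\label{plancherel}
\Pi|_H=\int^\oplus m(\Pi,\sigma)\,\sigma\;d\sigma .
\end{equation}
If $\sigma$ is a discrete series, $m(\Pi,\sigma)$ is the dimension of the space
$\mathcal N_\sigma=\operatorname{Hom}_H(\sigma,\Pi)$. The class of $u\otimes\bar w$
is then the contraction with $w$ of the component of $u$ in
$\mathcal N_\sigma\otimes\sigma$.

If $\Pi$ is a discrete series, $m(\Pi,\sigma)$ is also the multiplicity of $\Pi$ in
$\Ind_H^G\sigma$. Indeed, let $v$ be a $K$-finite unit vector of $\Pi$, and $d_\Pi$
the formal degree. This multiplicity is the rank of the projection defined by the
function $d_\Pi\overline{\langle gv,v\rangle}$. The vectors
$g\mapsto\int_H\varphi(gh)\sigma(h)w\,dh$, with $K$-finite $\varphi\in C_c^\infty(G)$
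and $w$, span a dense subspace of $\Ind_H^G\sigma$. By a change of variables, the
coefficient of the projection between two of them is the conjugate of
$d_\Pi\langle u\otimes\bar w,u'\otimes\bar w'\rangle_H$, where
$u=\int\overline{\varphi(g)}g^{-1}v\,dg$. Every $K$-finite $u$ arises in this way.

Put $\rho=\Pi$ if $D=H$, and $\rho=\Ind_H^G\sigma$ if $D=G$. In both cases $\rho$ is
a tempered representation of $G$, and $m(\Pi,\sigma)$ is the multiplicity of a
discrete series of $D$ in $\rho|_D$. For $D=G$, the next lemma is close to a result
of \cite{HHO}.

\begin{lemma}\label{zeta}
The number $m(\Pi,\sigma)$ does not depend on $\zeta$, and
$\dim W/W^0=\dim E\cdot m(\Pi,\sigma)$.
\end{lemma}

\begin{proof}
By induction in stages, $\rho=\Ind_P^G(\rho_0\otimes e^{i\zeta})$, where $P$ is the
parabolic subgroup of $G$ defined by a general element of $\fa$, and $\rho_0$ does
not depend on $\zeta$. In the compact picture $\rho(g)$ is norm continuous in
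$\zeta$, uniformly for $g$ in compact sets. So $\rho(\epsilon)$ is norm continuous
for all $\epsilon\in C^*_r(D)$. A discrete series is isolated in the tempered dual,
so its multiplicity is the rank of $\rho(\epsilon)$ for a fixed projection
$\epsilon$. This rank is constant. The second assertion follows, since
$\Pi(\lambda+\zeta,w\chi)=\Pi(\lambda+w^{-1}\zeta,\chi)$ for $w\in W_L$.
\end{proof}

For $\varphi\in C_c^\infty(\fg)$, let $\varphi_k$ be the image of $\varphi(Z)dZ$ by
$Z\mapsto\exp(Z/k)$, and $\hat\varphi(x)=\int e^{i\langle x,Z\rangle}\varphi(Z)dZ$.
By the Campbell-Hausdorff formula,
$\varphi_k*\varphi'_k=(\varphi*\varphi'+o(1))_k$, with $o(1)$ tending to $0$ in
$C_c^\infty(\fg)$. Let $\pi_k$ be attached to the orbit of $f_k$, where $f_k/k$
tends to a regular semisimple element $f$. Kirillov's formula, proved by Rossmann
\cite{Ro}, gives
\begin{equation}\label{kirillov}
k^{-\frac12\dim Gf}\,\Tr\pi_k\big((\varphi+o(1))_k\big)\longrightarrow
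\int_{Gf}\hat\varphi ,
\end{equation}
the integral being taken for the Liouville measure. The same holds for $H$.

Let $\pi_k$ be unitary representations of $G$. A bounded sequence of smooth vectors
$u_k\in\pi_k$ is \emph{localized at} $x\in\fg^*$ if
$k^{-1}Zu_k-i\langle x,Z\rangle u_k\to0$ for all $Z\in\fg$. We borrow this point of
view from Nelson and Venkatesh \cite{NV}. We say that $u_k$ is \emph{asymptotically
in} a sequence of subspaces if its distance to them tends to $0$.

\begin{lemma}\label{discrete}
Let $\pi_k$ be tempered representations of $D$, and $U'$ an open subset of a Weyl
chamber of $\ft_D^*$. A sequence localized at a point of $D\cdot U'$ is
asymptotically in the sum of the discrete series of $\pi_k$ with parameter in $kU'$.
\end{lemma}

\begin{proof}
We may assume that the point is $v\in U'$. Suppose that the assertion fails, project
on the orthogonal complement, and disintegrate. Along a subsequence we get
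irreducible tempered representations $\sigma_k$, which are not discrete series with
parameter in $kU'$, and unit vectors $u_k\in\sigma_k$ localized at $v$. Replace
$u_k$ by $\sigma_k(\varphi_k)u_k$, with $\hat\varphi(v)=1$. Then every monomial
$k^{-j}Z_1\cdots Z_j$ acts on $u_k$ by $\prod i\langle v,Z_l\rangle$, up to $o(1)$.
Apply this to generators of the centers of $\cU(\fd)$ and $\cU(\fk_D)$. We find that
$\sigma_k$ has infinitesimal character $kv+o(k)$, and a $K_D$-type of highest weight
$\mu_k=kv+o(k)$.

Now $\sigma_k$ is contained in a representation unitarily induced from a discrete
series of a cuspidal parabolic subgroup. The infinitesimal character is then
imaginary on the real coroots of the corresponding Cartan subgroup. As $v$ is
regular, there is no real root for $k$ large. So this Cartan subgroup is compact,
and $\sigma_k$ is a discrete series, with parameter $\nu_k$ of norm $k|v|+o(k)$. We
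have $\mu_k=\nu_k+\rho_n-\rho_c+S_k$, where $S_k$ is a sum of roots positive on
$\nu_k$. Since $|\nu_k+S_k|^2\geq|\nu_k|^2+|S_k|^2$, we get $S_k=o(k)$. Thus
$\nu_k\in kU'$, a contradiction.
\end{proof}

The next lemma is what allows non compact reduced spaces. It bounds the degree of a
vector by the energy of a solution of Nahm's equations.

\begin{lemma}\label{energy}
Let $\pi_k$ be a Hilbert sum of discrete series of $G$ (or of $H$), whose parameters
divided by $k$ stay in a compact subset of an open Weyl chamber. Filter each summand
as in Section \ref{alg}. If $u_k$ is localized at a regular elliptic point $x$, and
$R>e(x)$, then $u_k$ is asymptotically in $F_{kR}\pi_k$.
\end{lemma}

\begin{proof}
In this proof $K$ and $\fp$ refer to the group in question. Let $\num$ be the self
adjoint operator equal to $j$ on the orthogonal complement of $F_{j-1}$ in $F_j$.
Let $\Delta=-\sum Z_a^2$, for a real orthonormal basis $(Z_a)$ of $\fp$. On each
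summand $\Delta$ is the Casimir operator of $K$ plus a scalar, so it commutes with
$\num$. It is non negative, and the description of the highest weights of $\gr_j$
shows that $\num^2\leq C^2\Delta$ for $k$ large, with $C$ independent of $k$.

Let $Z\in\fp$ be real. It is skew adjoint and raises the filtration by at most $1$.
It changes the parity of $\num$, since $\theta$ is the conjugation by a central
element of $K$. So $Z=Z_++Z_-$, where $Z_\pm$ changes $\num$ by $\pm1$. Then
$[\num,Z]=Z_+-Z_-=-i\cdot i^{\num}Zi^{-\num}$, and therefore
\begin{equation}\label{speed}
\|[\num,Z]u\|\leq|Z|\,\|\Delta^{1/2}u\|,\qquad
\|Z_\pm u\|\leq|Z|\,\|\Delta^{1/2}u\| .
\end{equation}

Let $e(x)<R'<R$. Let $\Psi$ be a smooth function equal to $0$ below $R'$ and to $1$
above $R$, and put $u'_k=\Psi(\num/k)u_k$. We must show that $u'_k\to0$. By
\eqref{speed}, $[\Psi(\num/k),Z]u_k$ is bounded, so $u'_k$ is localized at $x$.
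Take the path \eqref{path}, and solve $\dot g=Z(t)g$, $g(0)=1$. Then $g(t)u'_k$ is
localized at $x(t)$. So, uniformly for bounded $t$,
$$\|\Delta^{1/2}g(t)u'_k\|=k|x(t)_\fp|\,\|u'_k\|+o(k).$$
As $Z(t)$ is skew adjoint, the derivative of $\|\num g(t)u'_k\|$ is bounded in
absolute value by $\|[\num,Z(t)]g(t)u'_k\|$. Integrating from $0$ to $t$, we obtain
$$kR'\|u'_k\|\leq\|\num u'_k\|\leq
k\big(C|x(t)_\fp|+e(x)\big)\|u'_k\|+o(k).$$
It remains to fix $t$ so large that $C|x(t)_\fp|+e(x)<R'$.
\end{proof}

Fix $\eta^0\in\Lambda\cap\cC$, and an open ball $U\subset\ft_D^*$ centered at $0$
with $\eta^0+\bar U\subset\cC$. Let $\Lambda_D$ be the weight lattice of $T_D$, $dv$
the Lebesgue measure which it determines, and
$$\Lambda_k=k\eta^0+(kU\cap\Lambda_D),\qquad d'=d+\dim T_D.$$
Let $R=\infty$; when $\fa=0$ we also allow $0<R<\infty$. Let $\vol_R(v)$ be the
orbifold Liouville volume of the reduced space for $\lambda'=\eta^0+v$ if
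$R=\infty$, and the volume of its part $\{e<R\}$ otherwise.

\begin{proposition}\label{weyl}
We have
$$\liminf_{k\to\infty}\ k^{-d'}\sum_{\eta\in\Lambda_k}\dim F_{kR}(W_\eta/W^0_\eta)
\ \geq\ \dim E\int_U\vol_R(v)\,dv .$$
\end{proposition}

\begin{proof}
Denote the left hand side by $\dim E\cdot m_\infty$. We may assume that it is finite
and, passing to a subsequence, that it is a limit. The parameter for the factor
other than $D$ is the same for all $\eta\in\Lambda_k$. By Lemma \ref{zeta} we may
replace $\zeta$ by $k\zeta$. Let $\rho_k$ be the resulting representation $\rho$.
The orbit for this factor, divided by $k$, tends to a closed regular orbit, which we
call $M_\infty$ if $D=H$ and $-O_\infty$ if $D=G$.

Let $U'$ be a slightly smaller ball than $\pm(\eta^0_D+U)$, with the sign $-$ if
$D=H$. For $k$ large, every discrete series $\pi$ of $D$ with parameter in $kU'$
comes from an element $\eta$ of $\Lambda_k$. Let $\mathcal N_\pi$ be its
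multiplicity space in $\rho_k$. If $R<\infty$, it contains $W_\eta/W_\eta^0$ and we
put $F_{kR}\mathcal N_\pi=F_{kR}(W_\eta/W_\eta^0)$. We put
$F_\infty\mathcal N_\pi=\mathcal N_\pi$. Let $P_k$ be the projection of $\rho_k$ on
the $D$-invariant subspace $\bigoplus_\pi F_{kR}\mathcal N_\pi\otimes\pi$.

If $R=\infty$, let $\Omega$ be the set of $x\in\fg^*$ with $x|_\fd\in D\cdot U'$. If
$R<\infty$, let $\Omega$ be the set of $H$-conjugates of the points $x\in M_\infty$
with $p(x)\in H\cdot U'$ and $e(x,-p(x))<R$. We claim that
\begin{equation}\label{claim}
P_ku_k-u_k\to0\quad\text{if $u_k$ is localized at a point of $\Omega$},
\end{equation}
and likewise along subsequences. For $R=\infty$ this is Lemma \ref{discrete}. For
$R<\infty$, we may assume that $u_k$ is localized at $x$, with $e(x)<R_1$,
$e(p(x))<R_2$ and $R_1+R_2=R$. By Lemmas \ref{discrete} and \ref{energy}, $u_k$ is
asymptotically in $F_{kR_1}\rho_k$, and also in
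$\bigoplus\mathcal N_\pi\otimes F_{kR_2}\pi$. The contraction of $F_{kR_1}\rho_k$
with $F_{kR_2}\pi$ lies in $F_{kR}\mathcal N_\pi$. So the projection of the first
space on the second lies in the image of $P_k$. This proves \eqref{claim}.

If $D=H$, put $X=M_\infty$ and $b=1$. If $D=G$, put
$X=G\times_H\{x\in\fg^*:x|_\fh\in O_\infty\}$, and let $b\in C_c^\infty(G/H)$,
$0\leq b\leq1$, act on $\rho_k$ by multiplication. In both cases $X$ is a
Hamiltonian $G$-space, of dimension $2n=2d'+\dim D/T_D$, and its reductions by $D$
at the points of $U'$ are our reduced spaces. Let $\kappa$ be the image in $\fg^*$
of $b^2$ times the Liouville measure. It is a tempered measure. Put
$T_k(\varphi)=k^{-n/2}\rho_k(\varphi_k)b$. For the Hilbert-Schmidt norm,
\begin{equation}\label{HS}
\|T_k(\varphi+o(1))\|_2^2\longrightarrow\int|\hat\varphi|^2d\kappa .
\end{equation}
For $D=H$ this is \eqref{kirillov}. For $D=G$, write $\rho_k=\Ind_H^G\sigma_k$. Then
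$$\|\rho_k(\varphi_k)b\|_2^2=\int_{G/H}b(g)^2\,
\Tr\Big(\int_H(\varphi_k^**\varphi_k)(ghg^{-1})\sigma_k(h)\,dh\Big)dg .$$
We apply \eqref{kirillov} to $H$, and use that restriction to $\fh$ is the Fourier
transform of integration along $\fh^\perp$.

The functions $\hat\varphi$ are dense in $L^2((1+|x|^2)\kappa)$. Along a further
subsequence, $\langle P_kT_k(\varphi),T_k(\varphi')\rangle$ tends to
$\langle\vartheta\hat\varphi,\hat\varphi'\rangle$, for an operator
$0\leq\vartheta\leq1$ on $L^2(\kappa)$. Multiplying $\hat\varphi$ by
$e^{i\langle x,Z\rangle}$ amounts, in the limit, to multiplying $T_k(\varphi)$ by the
unitary operator $\rho_k(\exp(Z/k))$. If $D=G$ we do so on the left, and it commutes
with $P_k$. If $D=H$ we do so on the right. Hence $\vartheta$ commutes with these
multiplications, so it is the multiplication by a function.

We have $\vartheta=1$ almost everywhere on $\Omega$. Otherwise, for some $c>0$, a
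point $x\in\Omega$ would lie in the support of the restriction of $\kappa$ to
$\{\vartheta<1-2c\}$. Let $(Z_a)$ be a basis of $\fg$. For every $j$, choosing
$\hat\varphi$ concentrated on this set and near $x$, we would get for $k$ large
$$\|(1-P_k)T_k(\varphi)\|_2^2>c\|T_k(\varphi)\|_2^2+
j\sum_a\big\|(k^{-1}Z_a-i\langle x,Z_a\rangle)T_k(\varphi)\big\|_2^2 .$$
The same inequality would then hold for some vector in the image of $T_k(\varphi)$.
Normalizing these vectors and letting $j\to\infty$ contradicts \eqref{claim}.

Finally let $\psi\in C_c^\infty(\fd)$, and let $\varphi$ be a probability density,
so that $\|\rho_k(\varphi_k)b\|\leq1$. Using \eqref{kirillov} for the discrete series
of $D$, we get
$$\int\vartheta\,|\hat\psi(x|_\fd)|^2|\hat\varphi(x)|^2d\kappa(x)
\leq\liminf k^{-n}\|P_k\rho_k(\psi_k)\|_2^2
\leq m_\infty\sup_{v\in U'}\int_{Dv}|\hat\psi|^2 .$$
Let $\varphi$ tend to the Dirac measure, and $b$ increase to $1$. By the
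Duistermaat-Heckman disintegration of the Liouville measure of $X$, we obtain
$$\int_{U'}\vol_R(\pm v-\eta^0_D)\Big(\int_{Dv}|\hat\psi|^2\Big)dv
\leq m_\infty\sup_{v\in U'}\int_{Dv}|\hat\psi|^2 .$$
By density in the Schwartz space and Fatou's lemma, we may replace $\hat\psi$ by any
function in $C_c^\infty(D\cdot U')$. Choose it so that the orbital integrals are at
most $1$, and equal to $1$ on a large compact subset of $U'$. Then let this compact
set and $U'$ increase.
\end{proof}

\section{The multiplicity formula}

\begin{theorem}\label{main}
Let $H\subset G$ be as in Section \ref{geom}, with $\fh$ containing no non zero
ideal of $\fg$. Let $\Pi$ and $\sigma$ be representations of $G$ and $H$ attached to
closed regular coadjoint orbits $M$ and $O$. Let $M_O$ be the reduced space, for any
choice of the shift $\lambda'$.

{\rm(a)} If $\Pi$ or $\sigma$ is a discrete series, and $M_O$ is compact, then
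$$m(\Pi,\sigma)=Q(M_O).$$

{\rm(b)} If $\Pi$ and $\sigma$ are both discrete series, then $H^i(M_O,\cL)=0$ for
$i>0$ and, whether $M_O$ is compact or not,
$$m(\Pi,\sigma)=\dim H^0(M_O,\cL)\in\mathbb N\cup\{\infty\}.$$

In both cases, the form $\langle\ ,\ \rangle_H$ is non degenerate on the
$\fh$-coinvariants of the Harish-Chandra module of $\Pi\otimes\bar\sigma$.
\end{theorem}

\begin{proof}
By Proposition \ref{coinv} and Lemma \ref{zeta}, it suffices to prove that $W^0=0$.
Suppose not. Take the basis $(\eta^i)$ of Lemma \ref{translation}, put
$\eta^0=\sum\eta^i$, and choose $U$ so small that $\eta^0+\bar U$ is interior to the
cone spanned by this basis. A positive proportion of the elements of $\Lambda_k$
then lie in $\sum\mathbb N\eta^i$. Take $R=\infty$ in case (a), and a large integer
$R$ in case (b). Lemma \ref{translation} and Proposition \ref{weyl} give
\begin{equation}\label{toomany}
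\liminf_{k\to\infty}\ k^{-d'}\sum_{\eta\in\Lambda_k}\dim F_{kR}W_\eta\ >\
\dim E\int_U\vol_R(v)\,dv .
\end{equation}

In case (a), $\dim W_\eta=\dim E\cdot RR(M_O,\cL\otimes\cO(\eta))$. By Kawasaki's
formula \cite{Ka}, a connected component $S$ of $M_O$, with generic stabilizer
$\Gamma_S$, contributes to this Riemann-Roch number
$$\sum_{\gamma\in\Gamma_S}\Tr\big(\gamma\,|\,\cL\otimes\cO(\eta)\big)
\int_S\frac{c_1(\cO(\eta))^d}{d!}+O(|\eta|^{d-1}).$$
An element $\gamma\neq1$ of $\Gamma_S$ is a non trivial element of finite order of a
Borel subgroup of $\mathbf D$. So its action on $\cO(\eta)$ defines a non trivial
character of $\Lambda_D$, and its term contributes $o(k^{d'})$ to the sum over
$\Lambda_k$. By Proposition \ref{rotation}, the terms $\gamma=1$ give a Riemann sum
for $\int_U\vol_\infty(v)dv$. So the two sides of \eqref{toomany} are equal, a
contradiction.

In case (b), the fixed locus of the circle in $\cY$ is compact, and the value of $e$
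on each of its components is linear in $\lambda'$. We take $R$ larger than these
values, for all $\lambda'\in\eta^0+\bar U$. As $e$ is proper, the K\"ahler cut
\cite{BGL} of $\cY$ at level $R$ is a compact orbifold $\bar\cY$ of volume
$\vol_R(v)$. As a complex orbifold it does not depend on $\lambda'$. It is the
quotient by $\C^*$ of the set of points of $\cY\times\C$ whose image in
$\operatorname{Spec}\C[N]^{K_H}\times\C$ is not the vertex. Its K\"ahler class is
$2\pi(c_1(\cO(\lambda'))+R[\infty])$, where $[\infty]$ is the divisor at infinity. A
section of degree at most $kR$ on $\cY$ has a pole of order at most $kR$ at
infinity. So Proposition \ref{coinv} and Kodaira's vanishing theorem give, for $k$
large and $\eta\in\Lambda_k$,
$$\dim F_{kR}W_\eta\leq RR\big(\bar\cY,\cL\otimes\cO(\eta)\otimes\cO(kR[\infty])\big).$$
The computation of case (a), applied to $\bar\cY$, shows that the left hand side of
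\eqref{toomany} is at most the right hand side. This is again a contradiction.
\end{proof}

Suppose that $\sigma$ is a discrete series. If $p$ is proper, every $M_O$ is compact.
So (a) contains the formula of \cite{DV} and, for linear groups, that of \cite{P3}.
An empty space is also compact. Hence, for any $p$, if $\sigma$ occurs in $\Pi|_H$,
then $p(M)$ contains every generic orbit near $O$. In particular $O$ is interior to
the closure of $p(M)$.

Suppose now that $\Pi$ is a discrete series, and that all the reduced spaces are
compact. Then \eqref{plancherel} and (a) give the complete decomposition, continuous
spectrum included:
$$\Pi|_H=\int^\oplus Q(M_O)\,\sigma\;d\sigma .$$

\end{document}
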